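# Random tableaux and tilings in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, after a one-time preprocessing, random lozenge or domino tilings of any region, with any weights, can be sampled exactly in time nearly linear in the area. The main tool is a new low-rank theorem for the totally nonnegative Grassmannian. Without preprocessing, we sample semistandard tableaux and boxed plane partitions in nearly quadratic time, and the ferromagnetic Ising model on the square lattice in nearly linear time at every temperature.

## 1. Introduction

Krattenthaler [1] turned a bijective proof of the hook-content formula into an exact sampler for semistandard tableaux and boxed plane partitions. For an $N\times N\times N$ box it makes $O(N^3)$ moves. He expected the average cost to be "probably quadratic", which is the size of the output, and he noted that the method does not extend to general regions. We ask whether random tilings of an arbitrary region can be generated in about the time needed to write them down.

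His own algorithm is cubic on average. Each entry of its hook tabloid $H$ is created as minus the number of horizontal moves in one slide, and afterwards only increases. The final tabloid is uniform, so the expected number of moves is at least $\sum_\rho \mathbb E\max(-H_\rho,0)=\Theta(N^3)$.

### Previous results

- The shuffling algorithms for hexagons [2] and weighted Aztec diamonds [3] also take order $N^3$ operations at linear size $N$. Coupling from the past with the usual Markov chains is slower [4].
- Wilson [5] samples perfect matchings of an $n$-vertex planar graph in $O(n^{3/2})$ arithmetic operations on long numbers. Mucha and Sankowski [6] improved this to $O(n^{\omega/2})$, where $\omega$ is the matrix multiplication exponent. Faster methods exist for special regions that correspond to spanning trees [7].
- Curticapean and Wang [8] proved that the exponent $\omega/2$ is optimal for exact counting with signed weights in algebraic models, even on square grids.
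- The zero-field ferromagnetic Ising model has an approximate $\tilde O(n^2)$ sampler on general graphs [9] and a nearly linear one at the tree uniqueness threshold [10]. For arbitrary couplings on $\mathbb Z^2$, the best bounds I know are the determinantal ones above.

### New results

Running times count bit operations on a random access machine with fair random bits. Input weights are rationals with $\operatorname{polylog} n$ bits. Write $Z(G)$ for the total weight of the perfect matchings of $G$.

**Theorem 1 (tilings).** Let $G$ be an $n$-vertex subgraph of $\mathbb Z^2$ with positive edge weights and $Z(G)>0$.

(a) There is a deterministic polynomial-time preprocessing of $G$, with $O(n\log n)$ bits of output, after which each independent exact sample of a weighted random perfect matching takes expected time $n\operatorname{polylog} n$.

(b) Suppose $G$ is connected, its weights are at most 1, and $Z(G-b-w)\le\kappa Z(G)$ for every black $b$ and white $w$, where $\kappa\ge1$. Then no preprocessing is needed, and the expected time is $n\operatorname{polylog}(n\kappa)$. One can also compute $Z(G)$ within a factor $1\pm\varepsilon$ in expected time $n\operatorname{polylog}(n\kappa/\varepsilon)$.

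The honeycomb lattice is a subgraph of $\mathbb Z^2$. So (a) covers lozenge and domino tilings of all regions, with or without holes.

**Theorem 2 (tableaux).** For any partition $\lambda$ with at most $b$ parts, a uniform semistandard tableau of shape $\lambda$ with entries at most $b$ can be sampled exactly, as a Gelfand–Tsetlin pattern, in expected time $b^2\operatorname{polylog}(b+\lambda_1)$. In particular, a uniform plane partition in an $N\times N\times N$ box takes expected time $N^2\operatorname{polylog}N$.

**Theorem 3 (Ising model).** Consider the zero-field Ising model on any $n$-vertex subgraph of $\mathbb Z^2$, with arbitrary couplings $\beta_e\ge0$ given by $x_e=e^{-2\beta_e}$. It can be sampled exactly in expected time $n\operatorname{polylog}n$. Its partition function can be computed within a factor $1\pm\varepsilon$ in expected time $n\operatorname{polylog}(n/\varepsilon)$.

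Theorems 1 and 3 rest on a structural result. A subspace of $\mathbb R^k$ is *nonnegative* if it is the row space of a full-rank matrix whose maximal minors $\Delta_I$ are all nonnegative. Place $1,\dots,k$ on a circle. Four sets are *in cyclic order* if they lie in four disjoint arcs occurring in that order. Matrix norms are operator norms unless marked otherwise.

**Theorem 4 (crossing blocks).** Let $\Pi$ be the orthogonal projector onto a nonnegative subspace of $\mathbb R^k$, let $A,B,C,D$ be in cyclic order, and let $0<\varepsilon<1/2$. Then one of the blocks $\Pi_{AC}$, $\Pi_{BD}$ is within $\varepsilon$ of a matrix of rank $O(\log k\,\log(k/\varepsilon))$.

**Limitations.** For a general region, Theorem 1(a) does not speed up the first sample, because the preprocessing evaluates about $n/2$ Kasteleyn determinants. The powers of the logarithms are large and have not been optimized.

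**Borrowed ideas.** The link between planar networks and nonnegative subspaces is due to Postnikov [11]. Nested dissection [12] was applied to sampling by Wilson [5]. Theorem 4 plays the role that the Monge property plays for planar shortest paths [13]. We also use multipole expansions [14], sparse embeddings of hierarchical low-rank matrices [15], and near-perfect matching ratios in the spirit of [16].

## 2. Tableaux: proof of Theorem 2

Write a row $\nu$ of length $m$ of a Gelfand–Tsetlin pattern as the integers $\ell_i=\nu_{m+1-i}+i-1$. Then $0\le\ell_1<\dots<\ell_m<N:=\lambda_1+b$. The next row $y$ must satisfy $\ell_i\le y_i<\ell_{i+1}$. By Weyl's dimension formula, the number of ways to complete the pattern below $y$ is proportional to
$$\operatorname{Van}(y)=\prod_{i<j}(y_j-y_i).$$
It suffices to sample $y$ with this weight in expected time $m\operatorname{polylog}N$.

Take independent standard exponential variables $w_1,\dots,w_m$ and put
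$$f(z)=\sum_i\frac{w_i}{z-\ell_i}.$$
On each interval $(\ell_i,\ell_{i+1})$ this function decreases from $+\infty$ to $-\infty$, so it has exactly one zero $z_i$ there. We output $y_i=\lfloor z_i\rfloor$.

*Correctness.* After normalization, $w$ is uniform on the simplex. By Lagrange interpolation, the map $w\mapsto\sum_iw_i\prod_{j\ne i}(z-\ell_j)$ is an affine bijection from $\{\sum w_i=1\}$ onto the monic polynomials of degree $m-1$. Positive $w$ correspond exactly to polynomials with one root in each interval. The Jacobian from roots to coefficients is $\operatorname{Van}(z)$, so the zeros have density proportional to $\operatorname{Van}(z)$. This is the Dixon–Anderson density [17].

Since $\int_y^{y+1}z^jdz$ is a monic polynomial of degree $j$ in $y$,
$$\int_{y+[0,1)^{m-1}}\operatorname{Van}(z)\,dz=\det\Big[\int_{y_i}^{y_i+1}z^{j-1}dz\Big]=\operatorname{Van}(y).$$
Thus $y$ has the required law.

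*Time.* Binary search finds all the $y_i$ from the signs of $f$ at $O(m\log N)$ integers. For each dyadic interval of integers containing some $\ell_i$, with centre $c$ and size $h$, store the moments $\sum w_i((\ell_i-c)/h)^p$ over that interval, for $p<t$. The integers other than a query point $z$ split into $O(\log N)$ dyadic intervals with $|z-c|\ge h$. On each of them the expansion
$$\frac1{z-\ell}=\sum_{p\ge0}\frac{(\ell-c)^p}{(z-c)^{p+1}}$$
has ratio at most $1/2$. So all queries can be answered with error $O(2^{-t}\sum w_i)$ in total time $m\operatorname{poly}(t,\log N)$.

Given $w_2,\dots,w_m$, the value $f(z)$ has density at most $N$. Hence the probability that $|f(z)|\le\delta$ at some possible query point is at most $2N^2\delta$. Reveal the bits of the $w_i$ as needed, and double $t$ until every sign is certain. The result is exact, and the expected time is $m\operatorname{polylog}N$.

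Plane partitions in a cube of side $a$ are the case $\lambda=(a^a)$, $b=2a$. ∎

## 3. Crossing blocks: proof of Theorem 4

We may assume that all $\Delta_I>0$. Indeed, multiply a basis matrix by the strictly totally positive matrix $(q^{(a-b)^2})_{a,b}$ and let $q\downarrow0$. The conclusion of the theorem is a closed condition.

Choose $I_0$ maximizing $\Delta_I$, and scale so that $\Delta_{I_0}=1$. Up to the order of the columns, the subspace is the row space of $[\,\mathrm{Id}\ \ X\,]$, where $X$ is indexed by $I_0\times I_0^c$. For $S\subseteq I_0$ and $T\subseteq I_0^c$ of equal size, put
$$\mu(S,T)=|\det X_{ST}|=\Delta_{(I_0\setminus S)\cup T}\in(0,1].$$

**Lemma 5.** Let $j$ be a positive multiple of 3. Let $S_1,S_2\subseteq I_0$ and $T_1,T_2\subseteq I_0^c$ be $j$-sets, with $S_1,S_2,T_1,T_2$ in cyclic order. Then
$$\mu(S_1,T_1)\,\mu(S_2,T_2)\le2^{2j-j^2/18}.$$

*Proof.* Order the rows $S_1\cup S_2$ along the circle, with $S_1$ first. Order the columns $T_2\cup T_1$ in the opposite direction, with $T_2$ first. For rows $a<a'$ and columns $c<c'$, the cyclic order is $a,a',c',c$. The three-term Plücker relation therefore reads
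$$\mu(Sa,Tc)\,\mu(Sa',Tc')=\mu(Sa,Tc')\,\mu(Sa',Tc)+\mu(S,T)\,\mu(Saa',Tcc'),\tag{1}$$
where $Sa$ means $S\cup\{a\}$.

Define $L$ by $2^{-L}=4^{-j}\mu(S_1,T_1)\mu(S_2,T_2)$. We first show that every minor of the block $S_1\times T_2$ is at least $2^{-L}$.

Take $S\subseteq S_1$, $S'\subseteq S_2$, $T\subseteq T_2$, $T'\subseteq T_1$, all of the same size. Change $S$ into $S'$ and $T$ into $T'$ one element at a time. For every pair consisting of a row step and a column step, drop the last term of (1). The product of the resulting inequalities telescopes to
$$\mu(S,T)\,\mu(S',T')\ge\mu(S,T')\,\mu(S',T).$$
Given $S$ and $T$, Laplace expansion and the bound $\mu\le1$ provide $T'$ and $S'$ with $\mu(S,T')\ge2^{-j}\mu(S_1,T_1)$ and $\mu(S',T)\ge2^{-j}\mu(S_2,T_2)$. Hence $2^{-L}\le\mu(S,T)\le1$.

Next we show that these minors must span a large range. Let $u(l,a,c)\in[-L,0]$ be $\log_2\mu$ for rows $a+1,\dots,a+l$ of $S_1$ and columns $c+1,\dots,c+l$ of $T_2$. Put $\nabla_vu(x)=u(x+v)-u(x)$ and
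$$v_1=(0,1,0),\quad v_2=(0,0,1),\quad v_3=(1,0,0),\quad v_4=(-1,1,1).$$
Note that $v_1+v_2=v_3+v_4$. For these minors, (1) says
$$2^{u(x)+u(x+v_1+v_2)}=2^{u(x+v_1)+u(x+v_2)}+2^{u(x+v_3)+u(x+v_4)}.$$
The AM–GM inequality gives
$$\nabla_{v_1}\nabla_{v_2}u(x)+\nabla_{v_3}\nabla_{v_4}u(x)\ge2.$$

Let $h=j/3$, and sum this over $x=(h,0,0)+\sum s_iv_i$ with $0\le s_1,\dots,s_4<h$. All these points have $l\ge1$ and $\max(a,c)+l+1\le j$, so every term is defined. Each of the two mixed differences telescopes in two variables and sums to at most $2Lh^2$. Thus $4Lh^2\ge2h^4$, that is, $L\ge j^2/18$. ∎

**Lemma 6.** Let $Y$ be a symmetric matrix indexed by $k$ points on a circle. Suppose certain blocks, together with their transposes, are called *light*, so that:

- every block with at most one row is light;
- whenever $A,B,C,D$ are in cyclic order, $Y_{AC}$ or $Y_{BD}$ is light.

Suppose arcs $A,B,C,D$ partition the circle and $Y_{AC}$ is light. Then $O(\log k)$ lightness tests find complementary arcs $U\supseteq A$ and $W\supseteq C$ such that $Y_{UW}$ is tiled by $O(\log k)$ light blocks.

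*Proof.* If $|B|\ge2$, halve it into $B_1,B_2$. The sets $A,B_1,B_2,C$ are in cyclic order. If $Y_{AB_2}$ is light, move $B_2$ into $C$. Otherwise $Y_{B_1C}$ is light, and we move $B_1$ into $A$. Either move halves $B$ and adds one light block to $Y_{AC}$. When one point remains, move it into $A$. Then treat $D$ in the same way. ∎

*Proof of Theorem 4.* Let $Y$ be the symmetric $k\times k$ matrix with blocks $X$, $X^{\mathsf T}$ and zeros elsewhere. Given $\varepsilon'$, choose a multiple $j=O(\log(k/\varepsilon'))$ of 3 with $2k\,2^{-j/36}\le\varepsilon'$. If all $j\times j$ minors of a submatrix of $X$ have modulus at most $2^{j-j^2/36}$, its singular values satisfy
$$\sigma_j^j\le\sigma_1\cdots\sigma_j\le k^j2^{j-j^2/36},$$
and so $\sigma_j\le\varepsilon'$.

Call a block of $Y$ light if it is within $\varepsilon'$ of a matrix of rank at most $2j$. The block $Y_{AC}$ is the direct sum of two submatrices of $X$, one of them transposed. If it is not light, then $X$ has a $j\times j$ minor exceeding $2^{j-j^2/36}$, with rows in one of $A,C$ and columns in the other. The same holds for $B,D$. The row sets of two such minors would be cyclically adjacent, contradicting Lemma 5. So Lemma 6 applies.

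Enlarge the four given sets to a partition into arcs, and suppose without loss of generality that $Y_{AC}$ is light. Lemma 6 gives $U,W$ and a tiling by $t=O(\log k)$ light blocks. Therefore
$$X=X_0+X_1+X_2,\qquad\operatorname{rank}X_1\le4jt,\qquad\|X_2\|\le2t\varepsilon',$$
where $X_0$ has no entries between $U$ and $W$.

The projector onto the row space of $[\,\mathrm{Id}\ \ X_0\,]$ has zero $U\times W$ block. Adding $X_1$ preserves a subspace of codimension at most $4jt$, so it changes the projector by a matrix of rank at most $8jt$. Adding $X_2$ moves each unit vector of the row space by at most $\|X_2\|$, so it changes the projector by at most $\|X_2\|$. Choose $\varepsilon'$ of order $\varepsilon/\log k$. ∎

## 4. Gluing in nearly quadratic time

### 4.1 The gluing formula

A *positive tensor* on a cyclically ordered set of *legs* is the vector $(\Delta_I)$ of maximal minors of a nonnegative subspace. It is zero on subsets of other sizes. The choice of first leg does not matter: moving the first column of a rank-$d$ basis matrix to the end, with sign $(-1)^{d-1}$, preserves all $\Delta_I$.

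Take two positive tensors with legs ordered as $(R_1,a_s,\dots,a_1)$ and $(a_1',\dots,a_s',R_2)$. Their product $\Delta$ is the tensor of the direct sum $V$ of the two subspaces. Let $N$ be its block-diagonal basis matrix. Let $R=R_1\cup R_2$, let $S$ be the set of the $2s$ paired legs, and let $k=|R|+|S|$. *Gluing* produces
$$\Delta'_I=\sum_K\Delta_{I\cup K}\qquad(I\subseteq R),$$
where $K$ contains exactly one of $a_i,a_i'$ for each $i$.

For each pair $a<a'$ form the column $e_a+(-1)^pe_{a'}$, where $p$ is the number of pairs nested between $a$ and $a'$. Let $T$ be the matrix of these columns, ordered by $a$. Then
$$\det[\,N_{I\cap R_1},\ NT,\ N_{I\cap R_2}\,]=\Delta'_I.\tag{2}$$
To see this, expand by multilinearity: sorting the columns moves each chosen $a'$ past exactly $p$ others. The same argument works for any noncrossing pairing of all the legs.

Assume $\Delta'\ne0$. Then $NT$ has rank $s$. Row reduction in (2) shows that $\Delta'$ is the tensor of
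$$V'=\{v_R:\ v\in V,\ vT=0\},$$
once the coordinates in $R_1$ are multiplied by $(-1)^s$. So gluing preserves positivity.

We store a subspace as its reflection $J=2\Pi-\mathrm{Id}$. Let $F'\subseteq\mathbb R^S$ be the column span of $T$, and let $F$ be its orthogonal complement in $\mathbb R^S$. Let $\Theta$ act as $+1$ on $F$ and $-1$ on $F'$. It is a signed permutation matrix exchanging $a_i$ with $a_i'$. Put
$$M=\Theta-J_{SS}.$$
If $M$ is invertible, the reflection of $V'$ is
$$J'=J_{RR}+J_{RS}M^{-1}J_{SR}.\tag{3}$$
Indeed, given $x\in\mathbb R^R$, let $z=M^{-1}J_{SR}x$, and let $x'$ be the right side of (3) applied to $x$. Then $J(x,z)=(x',\Theta z)$. Hence $(x+x',z+\Theta z)\in V$ and $(x-x',z-\Theta z)\in V^\perp$. These give $x+x'\in V'$ and $x-x'\perp V'$.

### 4.2 The algorithm

**Proposition 7.** There is an absolute constant $c$ with the following property. Let $\Lambda\ge2$ and $\eta\le(k\Lambda)^{-c}$. Suppose we are given a symmetric $\tilde J$, with $O(\log(1/\eta))$-bit entries, such that $\|\tilde J-J\|\le\eta$. A deterministic algorithm running in time $k^2\operatorname{polylog}(1/\eta)$ either returns $J'$ with error at most $(k\Lambda)^c\eta$ or reports failure. It does not fail if $\|M^{-1}\|\le\Lambda$.

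*Proof.* In this proof $\tilde O$ hides powers of $\log(1/\eta)$.

*Step 1: compression.* By Theorem 4, of any two crossing blocks of $\tilde J$, one is within $3\eta$ of a matrix of rank $r=\tilde O(1)$. Put $q=r\lceil\log_2(1/\eta)\rceil$.

To test a block, run Gaussian elimination with complete pivoting, stopping when all residual entries have modulus at most $6\eta$. Call the block and its transpose light if this happens in fewer than $q$ steps. A block within $3\eta$ of rank $r$ is light. Otherwise the product of its first $q$ pivots would be a minor of modulus greater than $(6\eta)^q$, whereas
$$\sigma_1\cdots\sigma_q\le2^r(3\eta)^{q-r}\le(6\eta)^q.$$
All numbers in the test are ratios of minors of order at most $q+1$. So exact arithmetic costs $\tilde O(1)$ per entry of the block.

Divide the legs into four nearly equal arcs, find a light opposite pair, and apply Lemma 6. This splits the legs into two arcs, each of size at least $\lfloor k/4\rfloor$. It also approximates the block between them, entrywise within $6\eta$, by an explicit product of rank $\tilde O(1)$. Recurse on both parts with their inherited cyclic orders. From a set of two or three legs, split off one leg.

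In time $\tilde O(k^2)$ we obtain a binary tree of *clusters*, of depth $O(\log k)$, and a matrix
$$\hat J=E+\sum_t(P_tQ_t^{\mathsf T}+Q_tP_t^{\mathsf T}),\qquad\|\hat J-J\|=O(k\eta).$$
Here $E$ is diagonal, and $P_t,Q_t$ have $\tilde O(1)$ columns supported on cluster $t$. We round their entries to $\tilde O(1)$-bit dyadic numbers, keeping the error bound. Multiplying a vector by $\hat J$ takes time $\tilde O(k)$.

*Step 2: a sparse system.* Write $\hat J_{SS}=E_{SS}+L\Sigma L^{\mathsf T}$. Here $L$ collects the columns of all $P_t,Q_t$, restricted to $S$, and the involution $\Sigma$ exchanges corresponding columns. Then $\hat M=\Theta-\hat J_{SS}$ is a Schur complement of the symmetric matrix
$$H=\begin{pmatrix}\Theta-E_{SS}&L\\L^{\mathsf T}&\Sigma\end{pmatrix}.$$
The variables of $H$ are the legs in $S$, together with $\tilde O(1)$ variables for each cluster. A leg is adjacent in $H$ only to its partner and to variables of clusters containing it. Variables of different clusters are not adjacent.

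*Step 3: an elimination order.* Put all $k$ legs on a circle and form a graph $\Gamma$ as follows. For each cluster with two children, join the first legs of the children by a chord. Join each $a_i$ to $a_i'$ outside the circle, without crossings.

Every cluster is connected in $\Gamma$, and all degrees are $O(\log k)$. Disjoint clusters have disjoint convex hulls, so two chords cross only if their clusters are nested. Hence any $m$ legs span $O(m)$ edges, with $O(m\log k)$ crossings. Replace the crossings by vertices of weight zero and apply the weighted planar separator theorem [12]. Then replace each crossing in the separator by the endpoints of its chords. This gives $\tilde O(\sqrt m)$ legs whose removal leaves components of at most $2m/3$ legs.

Apply this recursively to components. For a component $C$, let $X_C$ be its separator and let $\partial C$ be its set of outside neighbours in $\Gamma$. Assign to $C$ the legs in $X_C\cap S$ and the variables of those clusters that lie in $C$ and meet $X_C$. Since clusters are connected, every variable is assigned exactly once. Eliminate the variables of child components before those of their parent.

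Consider the variables assigned to $C$ and its descendants. Their other neighbours in $H$ are legs of $\partial C$ and variables of clusters that meet $C$ without lying in it. Each such cluster contains a leg of $\partial C$. So the triangular factors of $H$ have
$$\tilde O\Big(\sum_C|X_C|\,\big(|X_C|+|\partial C|\big)\Big)$$
nonzero entries.

The recursion has depth $O(\log k)$, so $\sum_C|X_C|^2=\tilde O(k)$. Each leg of $\partial C$ lies in $X_{C'}$ for an ancestor $C'$. For a fixed edge leaving $X_{C'}$, only $O(\log k)$ descendants $C$ contain its other end, and each has $|X_C|=\tilde O(\sqrt{|C'|})$. Thus $\sum_C|X_C||\partial C|=\sum_{C'}\tilde O(|C'|)=\tilde O(k)$. Factorization therefore takes $\tilde O(k^2)$ operations, and each subsequent solve takes $\tilde O(k)$.

*Step 4: precision.* Suppose $\|M^{-1}\|\le\Lambda$. Then $\|\hat M^{-1}\|\le2\Lambda$, so $\|H\|$ and $\|H^{-1}\|$ are at most $2^{\tilde O(1)}$. To avoid pivoting we factor $H+i\tau\,\mathrm{Id}$, with a sufficiently small $\tau=2^{-\tilde O(1)}$. The shift changes the inverse by at most $\tau\|H^{-1}\|^2$.

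Since $H$ is real and symmetric, every principal submatrix of $H+i\tau\,\mathrm{Id}$ has an inverse of norm at most $1/\tau$. So all pivots have modulus at least $\tau$. All Schur complements, both triangular factors, and the inverses of these factors have norm $2^{\tilde O(1)}$. These bounds survive, up to constant factors, any perturbation of norm at most $\tau/2$.

A rounding error in a Schur complement is equivalent to the same change in the corresponding entry of the original matrix. Rounding during substitution produces a small residual. Hence $\tilde O(1)$ bits of working precision suffice. Solving for each unit vector on $S$ and taking real parts gives an approximation $B$ to $\hat M^{-1}$, with error at most $\eta^2$, in time $\tilde O(k^2)$.

*Step 5: certification.* Check in the Frobenius norm that $\|B\|_F\le3k\Lambda$ and $\|\hat MB-\mathrm{Id}\|_F\le\eta$, and report failure otherwise. The checks pass if $\|M^{-1}\|\le\Lambda$. Whenever they pass, $\|MB-\mathrm{Id}\|=O(k^2\Lambda\eta)$. So $M$ is invertible and $\|B-M^{-1}\|=O(k^3\Lambda^2\eta)$.

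Return $\hat J_{RR}+\hat J_{RS}B\hat J_{SR}$, symmetrized and rounded. By (3) it has the stated accuracy. The checks and the output need $O(k)$ multiplications by $\hat J$. ∎

## 5. Sweeping through a network

A *positive network* is a connected $n$-vertex subgraph of $\mathbb Z^2$ with a positive tensor $\Delta^v$ on the half-edges (legs) at each vertex $v$. We assume that each tensor, scaled to Euclidean norm 1, can be computed to $t$ bits in time $\operatorname{poly}(t,\log n)$.

A *state* is a set $I$ of legs. Its weight is $\prod_v\Delta^v_{I_v}$, where $I_v$ is the part of $I$ at $v$. Let $Z$ be the total weight of the states that use exactly one leg of every edge, and assume $Z>0$. For edges $e\ne f$, define $Z^{ef}$ in the same way, except that neither leg of $e$ and both legs of $f$ are used. The *defect ratio* is
$$\rho=\max\Big(1,\ \max_{e\ne f}Z^{ef}/Z\Big).$$

### 5.1 Decomposition

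Start with the grid of lines that separates all lattice points. Alternately delete every second vertical line and every second horizontal line. Each time, keep the parity class that crosses fewer edges of the network.

After $2i$ steps the cells have side $2^i$, and at most $2n/2^i$ edges are crossed. So the nonempty cells form a binary tree of depth $O(\log n)$ whose root contains the whole network. We identify a cell with its child if it has only one.

Let $k_P$ be the number of edges leaving the cell $P$. For cells with sides of order $2^i$ we have $k_P=O(2^i)$ and $\sum k_P=O(n/2^i)$. Summing over all levels gives
$$\sum_Pk_P^2=O(n\log n).\tag{4}$$

Let $\operatorname{In}(P)$ be the tensor on the boundary legs of $P$ obtained by summing over states inside $P$. Define $\operatorname{Out}(P)$ likewise from the outside, which is a disc on the sphere. Both are nonzero, because $Z>0$.

Suppose $P$ has children $P_1,P_2$. Then $\operatorname{In}(P)$ is the gluing of $\operatorname{In}(P_1)$ and $\operatorname{In}(P_2)$, and $\operatorname{Out}(P_1)$ is the gluing of $\operatorname{Out}(P)$ and $\operatorname{In}(P_2)$. In both cases the common boundary is a single arc. By §4.1, all these tensors are positive.

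**Lemma 8.** In each of these gluings, $\|M^{-1}\|\le(3k\rho)^2$. At a vertex $v$, if $\Delta^v$ and $\operatorname{Out}(v)$ are scaled to norm 1, then gluing all their legs gives a number at least $(8\rho)^{-4}$.

*Proof.* Add the tensor of the remaining part of the sphere as a third direct summand. Now all legs are paired, without crossings. Let $\hat N$ and $\hat T$ be the resulting extensions of $N$ and $T$. By (2), $\det(\hat N\hat T)=Z$.

By Cramer's rule, an entry of $(\hat N\hat T)^{-1}\hat N$ is a determinant divided by $Z$. In that determinant the column of an edge $e$ is replaced by the column of a single leg, belonging to an edge $f$. Expanding by multilinearity bounds its modulus by $Z$ if $e=f$, and by $Z^{ef}$ otherwise. So all these entries have modulus at most $\rho$, and the projection
$$\Omega=\hat T(\hat N\hat T)^{-1}\hat N$$
has norm at most $2k\rho$.

Acting on row vectors, $\Omega$ fixes $V$ and kills $F$. Acting on column vectors, it fixes $F'$ and kills $V^\perp$. Therefore
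$$\|y\|\le3k\rho\,\|y-\Pi y\|\quad(y\in F),\qquad\|y'\|\le3k\rho\,\|\Pi y'\|\quad(y'\in F').$$
For a unit vector $z=y+y'\in\mathbb R^S$ it follows that
$$2\|Mz\|\ge2\langle Mz,\Theta z\rangle=\|Jz-\Theta z\|^2=4\|y-\Pi y\|^2+4\|\Pi y'\|^2\ge\frac4{(3k\rho)^2}.$$

At a vertex, use the same Cramer bound for two tensors, taking the rows of $\hat N$ orthonormal. The matrix $\hat N\hat T$ has order at most 4, and its inverse has norm at most $8\rho$. ∎

### 5.2 The sweep

**Proposition 9.** Given $K\ge2$ and $0<\delta<1/2$, a deterministic algorithm visits all vertices in a fixed order, in total time $n\operatorname{polylog}(nK/\delta)$. At each vertex $v$ it computes the linear functional
$$\Phi\longmapsto Z(\text{with }\Delta^v\text{ replaced by }\Phi)\,/\,Z,$$
with error at most $\delta\|\Phi\|/\|\Delta^v\|$. We may then replace $\Delta^v$ by any positive tensor that keeps $Z>0$. The algorithm may report failure, but only after the defect ratio of the current network has exceeded $K$.

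*Proof.* Compute the reflections of all $\operatorname{In}(P)$ from the leaves upward, using Proposition 7 with $\Lambda=O(nK)^2$. At the root, $\operatorname{Out}$ is a scalar. To visit a cell $P$, given $\operatorname{Out}(P)$:

1. Compute $\operatorname{Out}(P_1)$ and visit $P_1$.
2. Compute $\operatorname{Out}(P_2)$ from the updated $\operatorname{In}(P_1)$ and visit $P_2$.
3. Recompute $\operatorname{In}(P)$.

Changes inside $P$ do not affect $\operatorname{Out}(P)$. So every gluing uses tensors of the current network, and by Lemma 8 none fails while $\rho\le K$.

Every computed reflection depends on the vertex tensors through chains of $O(\log n)$ gluings. Each gluing multiplies the error bound by $(nK)^{O(1)}$. So an initial accuracy of $\delta^2(nK)^{-C\log n}$ suffices, for a large constant $C$.

At a leaf, recover the normalized entries of $\operatorname{Out}(v)$ from its projector as $\sqrt{\det\Pi_{II}}$, where $|I|$ is the dimension of the subspace. Before dividing, check that the computed denominator is at least $\frac12(8K)^{-4}$, and fail otherwise. The time bound follows from (4). ∎

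**Lemma 10.** Consider a random process that follows the sweep and replaces each tensor by one of at most four alternatives. Suppose its transition probabilities can be computed within $\delta$ from the sweep's output at accuracy $\delta^{O(1)}$. Suppose also that, for every $\delta>0$,
$$\mathbb P(\rho\text{ ever exceeds }K_0/\delta)\le\delta.$$
Then the process can be simulated exactly in expected time $n\operatorname{polylog}(nK_0)$. In expected time $n\operatorname{polylog}(nK_0/\varepsilon)$ we also obtain the probability of the realized trajectory within a factor $1\pm\varepsilon$.

*Proof.* Drive the process by independent uniform variables $U_v\in[0,1]$, whose bits are revealed as needed. For $j=1,2,\dots$, put $\delta_j=2^{-2^j}$. Run the sweep with $K=K_0/\delta_j$, computing probabilities within $\varepsilon\delta_j/(10n^2)$. Abort the run if any of the following happens:

- the sweep fails;
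- some $U_v$ is too close to a threshold for the choice to be certain;
- a chosen transition has computed probability below $\delta_j/n$.

After an abort, restart with the next $j$ and the same variables $U_v$.

A completed run agrees with the exact process, and the product of its computed probabilities has the required accuracy. Run $j$ aborts with probability $O(\delta_j)$ and costs $n\operatorname{poly}(2^j,\log(nK_0/\varepsilon))$. Summing over $j$ gives the bound. For sampling alone, take $\varepsilon=1/2$. ∎

## 6. Tilings: proof of Theorem 1

*Part (b).* Let $x_e$ be the edge weights. At a black vertex put $\Delta_{\{e\}}=x_e$. At a white vertex put $\Delta_I=1$ whenever $I$ omits exactly one leg. These are the tensors of a positive row vector and of a bidiagonal matrix of ones.

The states counted by $Z$ correspond to perfect matchings: an edge is matched when its black leg is used. If $w$ is the white end of $e$ and $b$ is the black end of $f$, the same correspondence gives
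$$Z^{ef}\le x_f\,Z(G-b-w).\tag{5}$$
So initially $\rho\le\kappa$.

At each black vertex, replace the tensor by its $i$-th nonzero term with probability $Z_i/Z$, where $Z_i$ is the partition function after that replacement. This produces a perfect matching with the correct law.

Each ratio $Z^{ef}/Z$ is a nonnegative supermartingale, since
$$\sum_{i:\,Z_i>0}\frac{Z_i}Z\cdot\frac{Z_i^{ef}}{Z_i}\le\frac{Z^{ef}}Z.$$
By the maximal inequality and a union bound over pairs of edges, Lemma 10 applies with $K_0=4n^2\kappa$. Dividing the weight of the sampled matching by its probability gives $Z(G)$.

*Part (a).* We show that a rescaling of the weights always achieves $\kappa\le4$. Put $m(b,w)=Z(G-b-w)/Z(G)$.

**Lemma 11.** In any bipartite graph with nonnegative weights and $Z(G)>0$, for black $b_0$, white $w$, and any edge $bu$ with $b$ black,
$$m(b_0,u)\,x_{bu}\,m(b,w)\le m(b_0,w).$$

*Proof.* If $b=b_0$ or $u=w$, this holds because $x_{bu}m(b,u)$ is the probability of the edge $bu$.

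Otherwise, superimpose a perfect matching of $G-b_0-u$, a perfect matching of $G-b-w$, and the edge $bu$. The resulting multigraph consists of a path from $b_0$ to $w$, doubled edges, and some number $c$ of longer even cycles. It splits in exactly $2^c$ ways into a perfect matching of $G$ and one of $G-b_0-w$.

The same multigraph arises from at most $2^c$ superpositions. Indeed, after $bu$ is removed, the matching to which each edge on a path belongs is forced by the path's endpoints. Summing weights proves the inequality. ∎

Delete the edges that lie in no perfect matching, and treat each component separately. In a connected bipartite graph in which every edge lies in a perfect matching, all $m(b,w)$ are positive [18, Theorem 4.1.1]. Fix a black vertex $b_0$ and put
$$\gamma_w=m(b_0,w),\qquad\gamma_b=\max_{u\sim b}x_{bu}\gamma_u.$$
Each graph $G-b_0-w$ is planar, so Kasteleyn's method [18, Chapter 8] computes these numbers in polynomial time. Lemma 11 says that $m(b,w)\gamma_b\le\gamma_w$.

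Store the list of deleted edges and the $O(\log n)$-bit integers
$$g_w=\lfloor\log_2\gamma_w\rfloor,\qquad g_b=\lceil\log_2\gamma_b\rceil.$$
Replace each weight $x_{bw}$ by $x_{bw}2^{g_w-g_b}$, kept in floating-point form. This multiplies the weights of all perfect matchings by the same factor, so their law is unchanged. The new weights are at most 1, and the new ratios are $m(b,w)2^{g_b-g_w}\le4$. Now apply part (b). ∎

## 7. The Ising model: proof of Theorem 3

Up to an explicit factor, the partition function is
$$Z_{\rm Is}(x)=\sum_\sigma\ \prod_{uv:\,\sigma_u\ne\sigma_v}x_{uv}.$$
Treat the components separately. Add the corners of all unit squares touching the component, and all lattice edges between the resulting sites. Give the new edges $x_e=1$. This only adds independent spins. Let $\mathcal V$ and $\mathcal E$ be the sets of sites and edges.

Around each site draw the diamond through the midpoints of its four lattice edges. The diamonds form a connected subgraph of a rotated square lattice. At a midpoint of degree two put $\Delta_{\{1\}}=\Delta_{\{2\}}=1$. At the midpoint of $e\in\mathcal E$, number the legs cyclically so that 1 and 2 belong to the same diamond, and put
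$$\Delta_{13}=\Delta_{24}=1+x_e^2,\qquad\Delta_{12}=\Delta_{34}=1-x_e^2,\qquad\Delta_{14}=\Delta_{23}=2x_e.$$
These numbers satisfy the Plücker relation, so they define a positive tensor for every $x_e\in[0,1]$.

Suppress the vertices of degree two. Replace each remaining vertex by a quadrilateral with alternating weights $\tanh2\beta_e$ and $1/\cosh2\beta_e$, and give the edges between quadrilaterals weight 1. This is the bipartite graph $G^Q$ of [19]. With the leg convention of §6, each quadrilateral has the tensor above divided by $1+x_e^2$.

A theorem of Nienhuis, Wu–Lin, Dubédat and Boutillier–de Tilière (see [19, §2.3]) states that
$$\Big(\sum_\sigma e^{\sum\beta_{uv}\sigma_u\sigma_v}\Big)^2=2^{|\mathcal V|}\prod_e\cosh(2\beta_e)\cdot Z(G^Q).$$
In our normalization this is the polynomial identity
$$Z_{\rm Is}(x)^2=2^{|\mathcal V|-|\mathcal E|}Z.\tag{6}$$

We claim that $\rho=1$ for all $x\in[0,1]^{\mathcal E}$. Every vertex tensor is invariant under complementing its set of legs, so $Z^{ef}=Z^{fe}$. Suppose $e$ and $f$ lie on distinct weight-1 edges $b_ew_e$ and $b_fw_f$ of $G^Q$. Then (5) and Lemma 11 give
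$$(Z^{ef}/Z)^2\le m(b_f,w_e)\,m(b_e,w_f)\le m(b_f,w_f)\le1.$$
If they lie on the same subdivided edge, the two defects cancel and $Z^{ef}\le Z$. This proves the claim.

The weight of each spin configuration is affine in $x_e$, so
$$Z_{\rm Is}=(1-x_e)\,Z_{\rm Is}|_{x_e=0}+x_e\,Z_{\rm Is}|_{x_e=1}.$$
When the sweep reaches $e$, set $x_e$ to 0 or 1 with probabilities proportional to these two terms. By (6), these probabilities are obtained from square roots of ratios that the sweep supplies. So Lemma 10 applies with $K_0=1$.

At the end, give an independent uniform spin to each cluster of edges with $x_e=0$. This is the Edwards–Sokal coupling [20], and it yields an exact Ising sample. If there are $c$ clusters, the trajectory has probability $2^c/Z_{\rm Is}$ times the product of the chosen coefficients $x_e$ or $1-x_e$. So Lemma 10 also gives $Z_{\rm Is}$ to the required accuracy. ∎
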